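\documentclass[a4paper]{amsart}
\usepackage[width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}

\begin{document}
\title{Type I blow-up for the energy-critical fractional heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine the blow-up rate of non-negative solutions to a non-local parabolic equation with critical Sobolev growth. More precisely, we study
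\[
u_t+(-\Delta)^su=u^{\frac{N+2s}{N-2s}}\quad\text{in }\R^N\times(0,T),
\]
where $0<s<1$, $N>4s$ and the initial datum is bounded. We prove that every finite time blow-up is of type I, with an asymptotic bound depending only on $N$ and $s$. No symmetry, decay or finiteness of the energy is assumed. The proof uses no monotonicity formula. It rests on a local energy inequality with a singular weight, in which the flux carried by concentrated bubbles has a favourable sign.
\end{abstract}
\maketitle

\section{Introduction}

This work is devoted to the blow-up rate for the Cauchy problem
\begin{equation}\label{prob}
\begin{cases}
u_t+(-\Delta)^su=u^p,&\text{in }\R^N\times(0,T),\\
u(\cdot,0)=u_0\ge0,&u_0\in L^\infty(\R^N),
\end{cases}
\end{equation}
where $s\in(0,1)$ and $p$ is the critical exponent $p_S:=\frac{N+2s}{N-2s}$. If the maximal existence time $T$ is finite, the blow-up is called of \emph{type I} when $(T-t)^{1/(p-1)}\norm{u(t)}_\infty$ stays bounded, and of \emph{type II} otherwise. At the critical exponent the equation has steady states, called bubbles, which are arbitrarily concentrated and all have the same energy. The question is whether a positive solution can blow up by concentrating along them. Let us first recall what is known.

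In the local case $s=1$, Giga and Kohn \cite{GK} showed that positive blow-up is of type I for $p<p_S$, and Quittner \cite{Q} obtained the corresponding Liouville theorem and universal bounds. For $p=p_S$, sign-changing type II solutions were predicted in \cite{FHV} for $3\le N\le6$ and later constructed, see for instance \cite{Sch,DMW,H}. Type II blow-up was excluded by Matano and Merle \cite{MM} for positive radial solutions, and by Collot, Merle and Rapha\"el \cite{CMR} near a bubble when $N\ge7$. Wang and Wei \cite{WW} excluded it for all non-negative solutions when $N\ge7$, and Miura, Takahashi and Zhou \cite{MTZ} have just removed the sign condition. These last two works are the closest to ours. Both start from the Giga--Kohn monotonicity formula.

In the case of fractional diffusion, the Fujita exponent goes back to Sugitani \cite{Su}, but much less is known about rates. The operator which appears in self-similar variables is no longer symmetric, and no monotonicity formula is available for general $s$ and $N$. Deng, Sire, Wei and Wu \cite{DSWW} found a substitute for $s=\frac12$, and classified blow-up when $N\le4$ and $p$ is below an explicit subcritical exponent. For $p=p_S$, solutions concentrating in infinite time were constructed in \cite{MSWZZ,CWWY}. The operator $(\partial_t-\Delta)^s$ does admit a monotonicity formula, and for it we refer to \cite{SWWY,GOX}. We are not aware of a result in the literature which excludes type II blow-up for \eqref{prob} with $s<1$ and $p=p_S$.

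Our main result is the non-local counterpart of the theorem of Wang and Wei.

\begin{theorem}\label{main}
Let $0<s<1$, $N>4s$ and $p=\frac{N+2s}{N-2s}$. There is a constant $C(N,s)$ such that every solution of \eqref{prob} with finite maximal existence time $T$ satisfies
\[
\limsup_{t\to T}\,(T-t)^{\frac1{p-1}}\norm{u(t)}_{L^\infty(\R^N)}\le C(N,s).
\]
In particular, the blow-up is of type I.
\end{theorem}

The rate is exact, since comparison with the ordinary differential equation gives $\norm{u(t)}_\infty\ge((p-1)(T-t))^{-1/(p-1)}$. The theorem covers every $s\in(0,1)$ when $N\ge4$, and the half-Laplacian when $N\ge3$. Notice that the condition $N\ge7$ of \cite{WW,MTZ} corresponds to $N>6s$. We do not treat the range $2s<N\le4s$.

The proof combines four ingredients.
\begin{itemize}
\item Rescaled test functions, as in Kaplan's method \cite{K}, bound the averages of $u$ at every scale below $(T-t)^{1/2s}$. This is the only a priori information that we use.
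\item The remainder in the linearization around a bubble is non-negative, by convexity. Testing with the dilation mode, we find that whatever lies outside the core of a bubble makes it expand. A Pohozaev sign of this kind is also central in \cite{WW}. Here we need it with no control on the number of other bubbles.
\item The part of $u$ which is not made of bubbles is bounded by the dissipation and by the errors in the bubbles. The strategy of bounding a solution by its dissipation, and closing with a local energy inequality, was used for subcritical problems by Bidaut-V\'eron \cite{BV} and, through elliptic compactness, by Guo, Ouyang and Xie \cite{GOX}. Our selection of cubes is a form of the doubling argument of \cite{PQS}.
\item We localize the energy with the weight $|x-x_0|^{-\delta}$. An expanding bubble loses weighted energy, and for small $\delta$ the rest of the flux can be absorbed. This gives a bound which is better than scale invariant.
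\end{itemize}

The paper is organized as follows. Section \ref{sec_prel} contains the notation and some preliminary results. In Section \ref{sec_lin} we study the linearized operator, and in Section \ref{sec_bub} the motion of a bubble. Section \ref{sec_away} deals with the solution away from the bubbles, and Section \ref{sec_energy} with the weighted energy. Theorem \ref{main} is proved in Section \ref{sec_proof}. Some open problems are collected in Section \ref{sec_open}.

\section{Preliminaries}\label{sec_prel}

\subsection{Functional setting}
From now on $N>4s$ and $p=p_S\in(1,3)$. We write
\[
A=(-\Delta)^s,\qquad a=\tfrac{N-2s}2,\qquad\jb x=(1+|x|^2)^{1/2},
\]
so that $ap=a+2s$ and $a>s$. We denote by $\jb{\cdot,\cdot}$ the $L^2$ pairing, by $G=A^{-1}$ the convolution with $c|x|^{-2a}$, and by $P_t$ both $e^{-tA}$ and its kernel. We recall that
\begin{equation}\label{kernel}
P_t(x)\simeq t\,(t^{1/2s}+|x|)^{-N-2s},\qquad|\nabla P_t(x)|\le C|x|^{-1}P_t(x).
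\end{equation}
The first estimate is in \cite{BG}. The second follows from it, since $\nabla P_t$ is $-2\pi x$ times the kernel in dimension $N+2$. By averaging the Poisson formula over the radius one has
\begin{equation}\label{harm}
\norm v_{C^2(B_{1/2})}\le C\int|v|\jb x^{-N-2s}\quad\text{if }Av=0\text{ in }B_1.
\end{equation}

By a solution we mean a non-negative mild solution which is bounded for $t$ in compact subsets of $[0,T)$. By the regularity theory in \cite{FR}, for $t$ in compact subsets of $(0,T)$ the functions $u$, $u_t$, $Au$ are bounded and uniformly continuous, and $u(\cdot,t)$ is bounded in $C^{2s+\alpha}$ for some $\alpha>0$. The equation is invariant under $u\mapsto\la^au(\xi+\la x,\la^{2s}t)$.

\subsection{A test function estimate}
\begin{lemma}\label{kaplan}
If $x\in\R^N$ and $0<R\le(T-t)^{1/2s}$, then $\fint_{B_R(x)}u(t)\le CR^{-a}$.
\end{lemma}
\begin{proof}
By scaling let $x=0$ and $R=1$. Let $\phi=c\jb x^{-N-2s}$ have integral one. Since $|A\phi|\le C\phi$, Jensen's inequality shows that $y=\int u\phi$ satisfies $y'\ge y^p-Cy$. If $y(t)$ were large, $y$ would blow up before time $t+1\le T$.
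\end{proof}

\begin{lemma}\label{ell}
Let $v\ge0$ and $f$ be bounded, with $Av=v^p-f$ and $\fint_{B_r}v\le C_0R^{-a}$ for all $r\ge R$. Set $M=R^{-a}+R^{-2a}\int_{B_{2R}}|f|$ and $\tilde v=v-G(\one_{B_R}Av)$. Then
\[
R^{-2a}\int_{B_R}v^p+R^{-N}\int|\tilde v|\jb{x/R}^{-N-2s}+\norm{\tilde v}_{L^\infty(B_{R/2})}\le C(C_0)M.
\]
\end{lemma}
\begin{proof}
Let $R=1$. Testing the equation with a cut-off function bounds the first term, and hence $\int_{B_1}|Av|$. This bounds the second term, and \eqref{harm} gives the third.
\end{proof}

\subsection{The bubbles}
Let $U=c\jb x^{-2a}$ solve $AU=U^p$. For $g=(\xi,\la)\in\R^N\times(0,\infty)$ we set
\[
U_g(x)=\la^{-a}U\Big(\frac{x-\xi}\la\Big)\simeq\la^ar_g(x)^{-2a},\qquad r_g(x)=\la+|x-\xi|.
\]
Distances between parameters are measured in the hyperbolic metric $|dg|/\la$, and for a curve we write $|\dot g|=(|\dot\xi|+|\dot\la|)/\la$. Let
\[
V=pU^{p-1},\qquad L=A-V,\qquad Z_0=aU+y\cdot\nabla U=a\frac{1-|y|^2}{1+|y|^2}U,\qquad Z_i=\partial_iU.
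\]
The functions $U,Z_0,\dots,Z_N$ belong to $L^2$, because $N>4s$. We use the following known facts.
\begin{enumerate}
\item[(F1)] If $0\le v\in L^{p+1}_{loc}$, $v\not\equiv0$ and $v=G(v^p)$, then $v=U_g$ for some $g$, see \cite{CLO,Li}.
\item[(F2)] The kernel of $L$ in $\dot H^s$ is spanned by $Z_0,\dots,Z_N$, and $L$ has Morse index one, see \cite{CFW,DDS}. Thus $L$ has a single negative eigenvalue $-\mu$ in $L^2$. Its normalized eigenfunction satisfies $|Y|\le CU^p$, see \cite[Appendix C]{FLS}.
\end{enumerate}
We fix $\psi_0,\dots,\psi_N\in C_c^\infty(B_1)$ with $\jb{\psi_i,Z_j}=\delta_{ij}$.

\subsection{Parameters}
Let $\kappa=s/4$ and $\gamma=\kappa/(2a)$, and fix $b$ with $\max\{1-\gamma,1/p\}<b<1$. We fix $q\in(1,\frac N{N-2s})$, and set $q_1=2-1/q$, in such a way that
\begin{equation}\label{q}
b(p-q)<q-1,\qquad b(p-q_1)<p(q_1-1).
\end{equation}
This is possible, since for $b=1$ and $q=\frac N{N-2s}=\frac{p+1}2$ both relations are equalities. Notice that $q_1\le q<\min\{2,p\}$. Next we fix $\e>0$, depending only on these numbers, such that
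\begin{equation}\label{eps}
8\e\le\kappa,\qquad\e q'<N,\qquad b(p-\e/a)>\max\{1,p(1-\gamma)\},
\end{equation}
and small enough for the applications of H\"older's inequality in Lemmas \ref{minimal} and \ref{bilinear}.

Three more parameters are chosen in Section \ref{sec_proof}, in this order: $\eta$ small, $\delta\in(0,\e/2]$ small, and $\Lambda\ge4$ large. Constants $C,c$ depend only on $N$ and $s$, and any other dependence is shown by a subscript. \emph{The symbol $o(1)$ denotes a quantity which tends to $0$ as $\eta\to0$, uniformly with respect to everything else.} We always assume that $\eta$ is small.

\section{Estimates for the linearized operator}\label{sec_lin}

We work with the norms
\[
\norm f_U=\int|f|U,\qquad\norm f_*=\int|f|U^p,\qquad\norm f_X=\int\jb z^{-N-3s/2}\norm f_{L^q(B_1(z))}\,dz.
\]
Clearly $\norm f_{L^q(B_R)}\le C_R\norm f_X$. By H\"older's inequality,
\begin{equation}\label{holder}
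\int|f|\jb y^{-N-3s/2}(1+|y-y_0|^{-\e})\,dy\le C\norm f_X\quad\text{for all }y_0\in\R^N.
\end{equation}
We begin with two properties of the free kernel.

\begin{lemma}\label{free}
Let $\phi=\jb y^{-N-s}$. For all $y\in\R^N$ and $\tau>0$,
\begin{equation}\label{free1}
\int_0^\tau\norm{P_t(\cdot-y)}_X\,dt\le C\int_0^\tau P_t(U^p)(y)\,dt+CP_\tau\phi(y)\le CU(y).
\end{equation}
Furthermore, there are $c_0>0$ and $R_0\ge2$ such that
\begin{equation}\label{free2}
P_t(VZ_0+c_0U^p)(y)\le0\quad\text{for all }|y|\ge R_0,\ t>0.
\end{equation}
\end{lemma}
\begin{proof}
Let $t_y=\jb y^{s/2}$. Since $q<\frac N{N-2s}$, we have $\int_0^1\norm{P_t(\cdot-y)}_{L^q(B_1(z))}dt\le C\jb{y-z}^{-N-2s}$. For $t\ge1$, \eqref{kernel} gives
\[
\norm{P_t(\cdot-y)}_X\le CP_t(y)+C\min\{\jb y^{-N-3s/2},t^{-N/2s}\}.
\]
Hence the times $t\le t_y$ contribute at most $C\phi(y)$. For $t\ge t_y$ the integrand is at most $CP_{t+1}(y)\simeq P_t(U^p)(y)$. If $\tau\le t_y$, then $\phi(y)\le CP_\tau\phi(y)$. If $\tau\ge t_y$, we use $\phi(y)\simeq\int_0^{t_y}P_{t+1}(y)\,dt$ instead. This proves the first inequality in \eqref{free1}. The second follows from $G(U^p)=U$ and $P_\tau U\le U$.

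Since $\int VZ_0=-a\int U^p$, for small $c_0$ the function $\Xi=VZ_0+c_0U^p$ is negative outside $B_2$ and satisfies $\int_{B_R}\Xi<0$ for some $R\ge2$. For $|y|\ge2R$, \eqref{kernel} yields $P_t\Xi(y)\le P_t(y)\big(\int_{B_R}\Xi+CR/|y|\big)$, which proves \eqref{free2}.
\end{proof}

The semigroup $P_t$ is contractive on $L^1(U\,dy)$, so $e^{-tL}$ acts on this space as well.

\begin{proposition}\label{linear}
Let $v\in C([0,\tau];L^1(U\,dy))$ be a mild solution of $v_t+Lv=F+\sum_i\alpha_i(t)Z_i$, and let
\[
\mc F=\norm{v(0)}_U+\norm{v(\tau)}_U+\int_0^\tau\Big(\norm F_U+\sum_i|\jb{v,\psi_i}|\Big)dt.
\]
Then, with $C$ independent of $\tau$,
\begin{gather}
\int_0^\tau\norm v_*\le C\mc F,\qquad\int_0^\tau\norm v_X\le C\mc F+C\int_0^\tau|\alpha|,\label{lin1}\\
\jb{v(\tau)-v(0),Z_0}=\int_0^\tau\jb{F,Z_0}+\norm{Z_0}_2^2\int_0^\tau\alpha_0.\label{lin2}
\end{gather}
\end{proposition}
\begin{proof}
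Testing with $Z_0$ gives \eqref{lin2}. Let $\Pi f=f-\sum\jb{f,\psi_i}Z_i$ and $\Pi_0f=\Pi(f-\jb{f,Y}Y)$. The operator $\Pi_0$ is bounded for $\norm\cdot_*$ and annihilates $Y$ and all the $Z_i$. Let $0\le k_t(x,y)\le e^{Ct}P_t(x-y)$ be the kernel of $e^{-tL}$. We claim that
\begin{equation}\label{claim}
\Gamma(y):=\int_0^\infty\norm{\Pi_0k_t(\cdot,y)}_*\,dt\le CU(y).
\end{equation}

We first show that $\Gamma$ is bounded. Only the times $t\ge1$ matter. The functional $f\mapsto(\Pi_0e^{-L/2}f)(x)$ is represented by a function $\phi_x$ which is orthogonal to $Y$ and to the $Z_i$, and is bounded in $L^1\cap L^2$ uniformly in $x$. By (F2) and the Fredholm alternative for $I-GV$ in $\dot H^s$, there is $\Phi_x$ with $L\Phi_x=\phi_x$ and $\norm{\Phi_x}_{p+1}\le C$. Since $V\in L^{N/3s}$, the function $V\Phi_x+\phi_x$ is bounded in $L^{2N/(N+4s)}$. Hence $\Phi_x=G(V\Phi_x+\phi_x)$ is bounded in $L^2$. Moreover $\Phi_x\perp Y$, so the spectral theorem gives
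\[
\int_1^\infty|\Pi_0k_t(\cdot,y)(x)|\,dt=\int_0^\infty|\jb{e^{-tL}k_{1/2}(\cdot,y),L\Phi_x}|\,dt\le\norm{k_{1/2}(\cdot,y)}_2\norm{\Phi_x}_2\le C.
\]
Thus $\Gamma\le C$. Duhamel's formula $e^{-tL}=P_t+\int_0^te^{-(t-t')L}VP_{t'}\,dt'$ yields $\Gamma\le CU+G(V\Gamma)$. Therefore a bound $\Gamma\le C\jb y^{-m}$ improves to $\Gamma\le C\jb y^{-\min\{m+s,2a\}}$, and \eqref{claim} follows in finitely many steps.

By \eqref{claim}, $\int_0^\tau\norm{\Pi_0v}_*\le C\mc F$. Solving $\frac d{dt}\jb{v,Y}=\mu\jb{v,Y}+\jb{F,Y}$ backwards from $\tau$ gives $\int_0^\tau|\jb{v,Y}|\le C\mc F$. Since $v=\Pi_0v+\jb{v,Y}\Pi Y+\sum\jb{v,\psi_i}Z_i$, the first estimate in \eqref{lin1} follows. For the second one we apply \eqref{free1} to $v_t+Av=Vv+F+\sum\alpha_iZ_i$, noticing that $\norm{Vv}_U=p\norm v_*$.
\end{proof}

\section{The motion of a bubble}\label{sec_bub}

In Sections \ref{sec_bub}--\ref{sec_energy} we suppose that $u$ is a solution on an open time interval containing $[-2\Lambda,0)$, and we consider times in $J=[-2\Lambda,-\frac12]$. By Lemma \ref{kaplan},
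\begin{equation}\label{morrey}
\fint_{B_r(x)}u(t)\le C\min\{r,1\}^{-a}\quad\text{for all }x\in\R^N,\ r>0,\ t\in J.
\end{equation}

\subsection{Branches of bubbles}
Let
\[
w_g(y)=\la^au(\xi+\la y,t)-U(y),\qquad d(t,g)=\norm{w_g}_*=\int|u-U_g|U_g^p,\qquad\tilde d=d+\la^{2N}.
\]
We say that $(t,g)$ is \emph{balanced} if $\jb{w_g,\psi_i}=0$ for all $i$.

\begin{lemma}\label{modul}
There are $\eta_0,\theta_0>0$ with the following property. If $d(t,g)\le\eta_0$, there is exactly one $g'$ within distance $\theta_0$ of $g$ such that $(t,g')$ is balanced. Both this distance and $d(t,g')$ are at most $Cd(t,g)$. The balanced pairs with $d<\eta_0$ form $C^1$ curves $g(t)$, along which
\begin{equation}\label{gdot}
|\dot g|\le C\int|u_t|U_g^p,\qquad\la^{2s}|\dot g|\le Cd+C\int_{B_1}\big((U+w_g)^p-U^p-Vw_g\big).
\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $g=(0,1)$. Near $g$, the map $g'\mapsto(\jb{w_{g'},\psi_i})_i$ differs by $O(d)$ in $C^1$ from the same map for $u=U$, because all derivatives can be put on $\psi_i$. The latter map vanishes at $g$ and has invertible differential. The first claims follow from the inverse and implicit function theorems. Differentiating the constraints gives $|\dot g|\le C\sum|\jb{u_t,\psi_i}|$, and we conclude using $u_t=-Lw_g+(U+w_g)^p-U^p-Vw_g$.
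\end{proof}

\begin{definition}\label{branch}
A \emph{branch} is a connected component of $\{(t,g)\text{ balanced}:t\in J,\ \tilde d<2\eta\}$ which contains a point with $\tilde d\le\eta$. The \emph{bubbles at time $t$} are the parameters $g_j=(\xi_j,\la_j)$ such that $(t,g_j)$ lies on a branch. We write $U_j,w_j,r_j$ for $U_{g_j},w_{g_j},r_{g_j}$, and $U_*=\sup_jU_j$, with $U_*=0$ if there are no bubbles.
\end{definition}

Every balanced pair with $\tilde d\le\eta$ gives a bubble, and every bubble has $\la_j=o(1)$. Two distinct bubbles are at a distance which tends to infinity as $\eta\to0$. Indeed, if their distance is at most $D$, then $\int|U_j-U_k|U_j^p\le C_D\eta$, and for small $\eta$ this contradicts the uniqueness in Lemma \ref{modul}.

Since $u$ and $u_t$ are bounded on $\R^N\times J$, the scales are bounded from below, and $g$ and $\tilde d$ are uniformly Lipschitz along branches. Hence branches extend continuously to their endpoints, and only finitely many of them have centres visiting a given ball. At an endpoint in the interior of $J$ we have $\tilde d=2\eta$.

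Let us define
\[
S_j=\{x\in B_{\la_j}(\xi_j):U_j/2\le u\le2U_j\},\qquad H_j=\la_j^{a-\kappa}r_j^{-N-2s+\kappa}.
\]
By Chebyshev's inequality $|S_j|\ge\frac34|B_{\la_j}|$. The sets $S_j$ are disjoint, since a common point would put the two bubbles at a bounded distance. If $k\ne j$, $\la_k\le\la_j$ and $D_{jk}=\la_j+|\xi_j-\xi_k|$, then the mean of $U_k$ on $B_{\la_j}(\xi_j)$ is at most $C\la_k^aD_{jk}^{-2a}=o(1)\la_j^{-a}$. Thus $U_k\le U_j/4$ on half of $S_j$, and
\begin{equation}\label{inter}
\int_{S_j}H_k|u-U_k|\ge c\,\la_k^{a-\kappa}\la_j^{a+2s}D_{jk}^{-N-2s+\kappa}.
\end{equation}

\subsection{An expansion property}
A bubble can shrink appreciably only because of much smaller structures in its core. We measure them by
\[
m(t,g)=\la^{-a}\int_{B_{2R_0\la}(\xi)\cap\{u>K\la^{-a}\}}u^p\,dx,\qquad K=\eta^{-b/p}.
\]

\begin{proposition}\label{expand}
There are $\theta\in(0,\frac14)$ and $C_1\ge1$ with the following property. If a branch stays within distance $\theta$ of $g(t_-)$ on $[t_-,t_+]$, then
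\[
\int_{t_-}^{t_+}\big(\la^{-2s}\norm{w_g}_X+|\dot g|\big)\,dt\le C_1\frac{\la(t_+)-\la(t_-)}{\la(t_-)}+C\int_{t_-}^{t_+}\la^{-2s}m\,dt+o(1).
\]
\end{proposition}
\begin{proof}
Rescale so that the interval is $[0,\tau]$ and $g(0)=(0,1)$. Then \eqref{morrey} becomes $\fint_{B_r(x)}u\le Cr^{-a}+o(1)$. Set
\[
w=u-U_g,\qquad V_g=pU_g^{p-1},\qquad\mc N=u^p-U_g^p-V_gw\ge0.
\]
The norms of $w$ and $w_g$ are comparable, and $w_t+Aw=V_gw+\mc N-\partial_tU_g$. We split $w=z+v$, where
\[
z(t)=P_tw^+(0)+\int_0^tP_{t-t'}\mc N(t')\,dt'.
\]
Since $w^+\le u$ and $\mc N\le u^p+CU^p$, we have $0\le z\le u+CU$. Let
\[
\mc X=\int_0^\tau(\norm w_X+|\dot g|),\qquad h=\int_0^\tau\norm z_*,\qquad\nu=\int_0^\tau\!\!\int_{B_{R_0}}\mc N.
\]

\emph{Step 1: the function $z$.} We test the equation of $w$ with $U_g^p$. We have $\int U_g^p\partial_tU_g=0$, $|AU_g^p|\le CU^p$ and, by \eqref{gdot}, $|\dot g|\le C(\eta+\norm{\mc N}_*)$. It follows that
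\[
\int_{t'}^t\norm{\mc N}_*\le C(1+t-t')\eta\quad\text{for }0\le t'<t\le\tau.
\]
Given $\tau_0\ge1$, we use Duhamel's formula for $z$ from $t'=\max\{0,t-\tau_0\}$. If $t'>0$, then $P_{\tau_0}z(t')\le C\tau_0^{-a/2s}+o(1)$. Hence in all cases $\norm{z(t)}_*\le C_{\tau_0}\eta+C\tau_0^{-a/2s}+o(1)$. Since $\tau_0$ is arbitrary, $\sup_t\norm{z(t)}_*=o(1)$. The means of $z$ on unit balls are bounded, so $\int z(\tau)\jb y^{-N-s}=o(1)$ as well. Integrating \eqref{free1} against the non-negative sources of $z$, we obtain
\begin{equation}\label{zX}
\int_0^\tau\norm z_X\le Ch+o(1).
\end{equation}
In the same way \eqref{free2} gives
\begin{equation}\label{zsign}
\int_0^\tau\jb{Vz,Z_0}\le-c_0h+C\nu+C\eta.
\end{equation}

\emph{Step 2: the function $v$.} It solves $v_t+Av=V_gw-\partial_tU_g$ with $v(0)=-w^-(0)$. Since $w^-(0)\le U\in L^2$, we have $\norm{v(0)}_U=o(1)$. For $R\ge1$ we have $P_t(U\one_{\{|y|>R\}})\le C\min\{U,R^{-2a}\}$, and so
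\[
\int_{|y|>R}|v(\tau)|U\le o(1)+C(R^{-s/2}+R^{4s-N})\mc X.
\]
On the other hand $\norm{v(\tau)}_*=o(1)$ by Step 1. Therefore $\norm{v(\tau)}_U\le o(1)(1+\mc X)$. We now write
\[
v_t+Lv=Vz+F'+\dot\la Z_0+\sum_{i\ge1}\dot\xi_iZ_i,\qquad\norm{F'}_U\le C\theta(\norm w_*+|\dot g|).
\]
Since $g(t)$ is balanced, $|\jb{v,\psi_i}|\le C\theta\norm w_*+C\norm z_*$. Thus Proposition \ref{linear} applies with $\mc F\le Ch+C\theta\mc X+o(1)(1+\mc X)$. The first estimate in \eqref{lin1} and \eqref{gdot} give $\int_0^\tau|\dot g|\le C(\mc F+h+\nu)$. Then the second estimate and \eqref{zX} give, for small $\theta$,
\[
\mc X\le C(h+\nu)+o(1).
\]
Furthermore, by \eqref{lin2} and \eqref{zsign},
\[
c_0h\le\norm{Z_0}_2^2(\la(\tau)-1)+C\nu+C\theta\mc X+o(1)(1+\mc X).
\]
Decreasing $\theta$, we conclude that $\mc X\le\frac12C_1(\la(\tau)-1)+C\nu+o(1)$ for some $C_1\ge1$.

\emph{Step 3: the core.} Where $u>K\la^{-a}$ we have $\mc N\le u^p$. In the rest of $B_{R_0}$ we have $\mc N\le CK^{p-q_1}|w|^{q_1}$, and
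\[
\int_{B_{R_0}}|w|^{q_1}\le\norm w_{L^1(B_{R_0})}^{q_1-1}\norm w_{L^q(B_{R_0})}\le C\eta^{q_1-1}\norm w_X.
\]
By \eqref{q}, $K^{p-q_1}\eta^{q_1-1}=o(1)$. Hence $\nu\le o(1)\mc X+C\int_0^\tau m$, and the claim follows.
\end{proof}

\section{Local behaviour away from the bubbles}\label{sec_away}

In this section the time $t\in J$ is fixed.

\subsection{Weighted quantities}
Let $\bar u=\max\{u,\sup_j\la_j^{2s}U_j^p\}$. It satisfies \eqref{morrey} too. Indeed, on $B_r(x)$ the bubbles with $r_j(x)\ge2r$ have $\la_j^{2s}U_j^p\le Cr^{-a}$. For the other ones $\int\la_j^{2s}U_j^p\le C\int_{S_j}u$, and the sets $S_j\subset B_{2r}(x)$ are disjoint. We introduce the weights
\[
\Omega_0=(1+|x|^a\bar u)^{-\e/a},\qquad\Omega=|x|^{-\delta}\Omega_0,\qquad\omega(g)=(|\xi|+\la)^{-\delta}\Big(\frac\la{|\xi|+\la}\Big)^\e.
\]
If $x=\xi+\la y$, $y_0=-\xi/\la$ and $\bar v=\la^a\bar u(x)$, a direct computation gives
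\begin{equation}\label{weights}
c\jb y^{-2\e}(1+\bar v)^{-\e/a}\le\frac{\Omega(x)}{\omega(g)}\le C\jb y^{2\e}(1+|y-y_0|^{-\e})(1+\bar v^{-\e/a}).
\end{equation}
Moreover
\begin{equation}\label{slow}
\omega(g)\le C_R(\la/\la')^\e\,\omega(g')\quad\text{if }\la'\le\la\text{ and }|\xi-\xi'|\le R\la.
\end{equation}
Writing $\omega_j=\omega(g_j)$, we define
\begin{gather*}
f_0=u^p\one_{\{u>2U_*\}},\qquad\mathfrak h=\sum_{|\xi_j|\le20}H_j|u-U_j|,\\
\mc D=\int|x|^{-\delta}\jb x^{-N-s}u_t^2,\qquad\mc U=\int|x|^{-\delta}\jb x^{-N-s}u^{p+1},\qquad\mc Q=\int_{B_{11}}\Omega f_0^2,\\
\mc H=\sum_{|\xi_j|\le20}\omega_j\big(\la_j^{-2s}\norm{w_j}_X+|\dot g_j|\big),\qquad\mc M=\sum_{|\xi_j|\le10}\omega_j\la_j^{-2s}m(t,g_j).
\end{gather*}
Notice that $\bar u\le Cu$ on $\{u>2U_*\}$.

\begin{lemma}\label{sums}
With all centres restricted to $\overline B_{20}$, we have
\begin{gather}
\int\Omega\mathfrak h+\sum_{j\ne k}\int\Omega U_j^pU_k^p\le C\mc H,\label{sum1}\\
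\mc M\le CK^{-p+\e/a}\mc Q+CK^{-\kappa/2a}\mc H.\label{sum2}
\end{gather}
\end{lemma}
\begin{proof}
For $g=g_k$ we have $\bar v\ge U^p$ in \eqref{weights}, so $\Omega\le C\omega_k\jb y^{\kappa}(1+|y-y_0|^{-\e})$. By \eqref{holder},
\begin{equation}\label{Hk}
\int(\Omega+\omega_k)H_k|u-U_k|\le C\omega_k\la_k^{-2s}\norm{w_k}_X,
\end{equation}
which bounds $\int\Omega\mathfrak h$. If $\la_k\le\la_j$, we integrate separately over $|x-\xi_k|\le D_{jk}/2$ and over its complement, and find
\[
\int\Omega U_j^pU_k^p\le C\omega_k(D_{jk}/\la_k)^\kappa\la_k^a\la_j^{a+2s}D_{jk}^{-N-2s}.
\]
Summing over $j$ by means of \eqref{inter}, and then over $k$ by means of \eqref{Hk}, we obtain \eqref{sum1}.

Let $x$ belong to the set in the definition of $m(t,g_j)$. If $u(x)>2U_*(x)$, then \eqref{weights} gives
\[
\omega_j\la_j^{-a-2s}u^p\le C\Omega f_0^2\,(\la_j^au)^{-p+\e/a}.
\]
For fixed $x$ there are boundedly many such $j$ at each dyadic scale, and all have $\la_j^au>K$. This yields the first term in \eqref{sum2}.

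Otherwise $u(x)\le2U_k(x)$ for some $k$, and then $r_k(x)\le CK^{-1/a}\la_j$. Such points contribute to $m(t,g_j)$ at most $C\sum_k(\la_k/\la_j)^a$, where $\la_k\le CK^{-1/a}\la_j$ and $D_{jk}\simeq\la_j$. For these pairs \eqref{slow} and \eqref{inter} give
\[
\omega_j\la_j^{-2s}(\la_k/\la_j)^a\le C(\la_k/\la_j)^{\kappa-\e}\,\omega_k\int_{S_j}H_k|u-U_k|.
\]
We sum as before and obtain the second term.
\end{proof}

\subsection{A compactness lemma}
For a dyadic cube $Q$ with centre $\xi_Q$ and side $\ell$ we set $\mathfrak m(Q)=\omega(\xi_Q,\ell)\ell^{-2s}$. We call $Q$ \emph{heavy} if $\int_Q\Omega f_0^2\ge\mathfrak m(Q)$. A cube is \emph{$R$-minimal} in a family if no smaller cube of the family meets $B_{R\ell}(\xi_Q)$. The explicit power of $\eta$ in the next lemma will be important.

\begin{lemma}\label{minimal}
There is $R_1\ge\sqrt N$, and for each small $\eta$ there is $k=k(\eta)\ge1$, with the following property. Let $Q$ be an $R_1$-minimal heavy cube with $|\xi_Q|\le12$ and $\ell\le1/k$. Then
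\[
\int_Q\Omega\mathfrak h\ge\eta^{1-\gamma}\mathfrak m(Q)\qquad\text{or}\qquad\ell^{2s}\int_{B_{k\ell}(\xi_Q)}u_t^2\ge\frac1k.
\]
\end{lemma}
\begin{proof}
We argue by contradiction. Then there is a sequence of counterexamples with $R_1\to\infty$, $\eta\to0$, and $k$ as large as we wish in terms of $\eta$. The solution, the time and $\delta$ may vary. We omit the index and pass to subsequences freely. Rescale $Q$ to the unit cube centred at $0$, and divide $\Omega$ by $\omega(\xi_Q,\ell)$. Since the cubes of half side near $Q$ are not heavy, for each fixed $R$ we eventually have
\begin{equation}\label{contra}
\int_Q\Omega f_0^2\ge1,\quad\int_{B_R}\Omega f_0^2\le C_R,\quad\int_Q\Omega\mathfrak h\le\eta^{1-\gamma},\quad\int_{B_k}u_t^2\le\frac1k.
\end{equation}
Also $\fint_{B_r(x)}u\le C\min\{r,k\}^{-a}$. By \eqref{weights}, $f_0$ is bounded in $L^{r_0}_{loc}$ with $r_0=2-\e/(ap)$. A bubble with $r_j(0)>2R$ satisfies $U_j\le C$ on $B_R$ when $R\ge1$. Hence
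\begin{equation}\label{split}
u^p\le f_0+2^p\sum_{r_j(0)\le2R}U_j^p+C\quad\text{in }B_R.
\end{equation}

\emph{Step 1: the bubbles near $Q$ have small mass.} Let $R=4\sqrt N$ and $\sigma=\sum_{r_j(0)\le2R}U_j$. For $x\in Q$ and $r\le4R$, Lemma \ref{ell} gives
\[
\sum_{r_j(x)\le r}\la_j^a\le C\int_{B_r(x)}u^p\le C(r^a+r^{N/2})\le Cr^a.
\]
Thus, for every $r>0$, the terms of $\sigma(x)$ with $r_j(x)\ge r$ add up to at most $Cr^{-a}$. The other terms satisfy $U_j\le Cr^{4s}H_j$. Choosing $r$ with $Cr^{-a}=\sigma(x)/2$, we get $\sigma^{2p-1}\le C\sum_{r_j(0)\le2R}H_j$. Since $u\le2|u-U_j|$ on $\{u>2U_*\}$, it follows that
\[
f_0^2\le C\mathfrak h\quad\text{in }Q\cap\{u\le2^{p+1}\sigma\}.
\]
By \eqref{contra}, the set $S'=Q\cap\{u>2U_*,\ u>2^{p+1}\sigma\}$ therefore satisfies $\int_{S'}\Omega u^{2p}\ge\frac12$.

By Lemma \ref{ell} and \eqref{split}, on $S'$ we have
\[
u/2\le u-2^p\sigma\le C+G\big(\one_{B_R}(f_0+|u_t|)\big).
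\]
Since $\frac{2N}{N-4s}>2p$ and $\e$ is small, the Hardy--Littlewood--Sobolev inequality and \eqref{weights} show that $\Omega u^{2p}\one_{S'}$ is bounded in $L^{1+c}$. So the set where $u$ is large, which has small measure, carries a small part of the integral. By \eqref{weights}, so does the set where $u$ is small. Hence there is $S\subset S'$ with $|S|\ge c$ on which $c\le u\le C$.

On $S$ we have $\Omega\ge c$ and $|u-U_j|\ge c$ for all $j$. Now \eqref{contra} gives, for every fixed $R$, the bound $\sum_{r_j(0)\le R}\la_j^{a-\kappa}\le C_R\eta^{1-\gamma}$. Since $(1-\gamma)a>a-\kappa$, we deduce that
\begin{equation}\label{mass}
\eta^{-1}\sum_{r_j(0)\le R}\la_j^a\to0\quad\text{for every fixed }R.
\end{equation}

\emph{Step 2: the limit.} By \eqref{split} and \eqref{mass}, $u^p$ is locally equi-integrable. By Lemma \ref{ell} and \eqref{harm}, $u$ is precompact in $L^1_{loc}$. So $u\to u_\infty$ in $L^p_{loc}$. We have $u_\infty\not\equiv0$ because of $S$, and $u_\infty^p\in L^{r_0}_{loc}$ by \eqref{split}, with $pr_0\ge p+1$. Lemma \ref{ell} also gives $|u_\infty-G(\one_{B_R}u_\infty^p)|\le CR^{-a}$ in $B_{R/2}$. Hence $u_\infty=G(u_\infty^p)$, and $u_\infty=U_{g_\infty}$ by (F1).

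By Lemma \ref{modul} there are balanced parameters $g\to g_\infty$ with $d:=d(g)\to0$. By \eqref{mass} they are not bubbles in the sense of Definition \ref{branch}. Their original scale is $O(1/k)$, so for $k$ large we must have
\begin{equation}\label{dlarge}
d\ge\eta/2.
\end{equation}

\emph{Step 3: a quantitative bound.} After a bounded change of scale and centre, let $g=(0,1)$. Set $w=u-U$, $\mc N=u^p-U^p-Vw$ and $\rho=\norm w_{L^q(B_2)}\to0$. Let $B$ be the ball of radius $\eta^{-2/a}$, and $v=G(\one_Bu^p)-U$. For $k$ large, Lemma \ref{ell} gives $\norm{w-v}_*+\norm{w-v}_{L^q(B_2)}\le C\eta^2$. Furthermore
\[
Lv=\one_B\mc N+F',\qquad F'=V(w-v)-\one_{B^c}(Vw+U^p),\qquad\norm{F'}_U\le C\eta^2.
\]
We apply Proposition \ref{linear} to the stationary function $v$, divide by $\tau$ and let $\tau\to\infty$. Since $\mc N\ge0$ and $Z_0\le-cU$ outside $B_2$, \eqref{lin1} and then \eqref{lin2} give
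\[
d+\rho\le C\int_B\mc NU+C\eta^2\le C\int_{B_2}\mc N+C\eta^2.
\]
Let $M=\rho^{-b}$ (if $\rho=0$ the last integral vanishes). In $B_2\cap\{u\le M\}$ we have $\mc N\le CM^{p-q}|w|^q$. In the rest of $B_2$ we have $\mc N\le u^p\le f_0+2^p\sum_{r_j(0)\le4}U_j^p$. Therefore
\[
d+\rho\le C\rho^{q-b(p-q)}+C\rho^{b(p-\e/a)}+C\sum_{r_j(0)\le4}\la_j^a+C\eta^2.
\]
Both powers of $\rho$ are larger than one, by \eqref{q} and \eqref{eps}. By \eqref{mass} we conclude that $d/\eta\to0$, which contradicts \eqref{dlarge}.
\end{proof}

\begin{proposition}\label{away}
We have
\[
\mc Q\le C\eta^{\gamma-1}\mc H+C_\eta(\mc D+1),\qquad\mc M\le o(1)\mc H+C_\eta(\mc D+1).
\]
\end{proposition}
\begin{proof}
We start with a remark on families of dyadic cubes whose sides are locally bounded from below. If $Q$ is not $R$-minimal, we pass to a smaller cube of the family which meets $B_{R\ell}(\xi_Q)$, and we repeat. We reach an $R$-minimal cube $Q'$ within distance $C_R\ell$ of $Q$. A given $Q'$ is reached from at most $C_R$ cubes of each side $\ell\ge\ell'$. By \eqref{slow} and $\e<2s$, the sum of $\mathfrak m(Q)$ over all these cubes is at most $C_R\mathfrak m(Q')$.

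Since $u$ is bounded, the sides of heavy cubes are locally bounded from below. Fix a small dyadic number $\ell_0\le1/k(\eta)$, and cover $B_{11}$ by the maximal non-heavy cubes of side at most $\ell_0$. Each of them has side $\ell_0$ or has a heavy parent. By the remark,
\[
\mc Q\le C_\eta+C\sum\mathfrak m(Q'),
\]
where the sum runs over $R_1$-minimal heavy cubes to which Lemma \ref{minimal} applies. These cubes are disjoint. By \eqref{sum1}, those satisfying the first alternative contribute at most $C\eta^{\gamma-1}\mc H$.

To the family of the remaining ones we apply the remark again, with $R=3k$. For the resulting cubes the balls $B_{k\ell}(\xi_Q)$ have overlap at most $C_\eta$, since two of them can meet only if they have the same radius. Moreover $\mathfrak m(Q)\le C_\eta\int_{B_{k\ell}(\xi_Q)}|x|^{-\delta}u_t^2$. This proves the first estimate. The second follows from \eqref{sum2}, since $K^{-p+\e/a}\eta^{\gamma-1}=o(1)$ by \eqref{eps}.
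\end{proof}

\section{A weighted energy inequality}\label{sec_energy}

Let $\chi\in C_c^\infty(B_2)$ be radial and non-increasing, with $\chi=1$ in $B_1$. Let $\chi_\ell=\chi(\cdot/\ell)$ and
\[
W_0=\delta\int_0^1\ell^{-\delta}\chi_\ell\,\frac{d\ell}\ell,\qquad W=W_0+\chi,\qquad\mc C=\delta\int_0^1\ell^{-\delta}[A,\chi_\ell]\,\frac{d\ell}\ell.
\]
Regarding $W_0$ also as a function of $r=|x|$, we have
\begin{equation}\label{W}
|x|^{-\delta}\one_{B_1}\le W\le2|x|^{-\delta}\one_{B_2},\qquad\delta r^{-\delta}\one_{\{r\le1\}}\le-rW_0'(r)\le2\delta r^{-\delta}.
\end{equation}
The weighted energy is
\begin{equation}\label{E}
E(t)=\int W\Big(\frac12uAu-\frac{u^{p+1}}{p+1}\Big)=\int W\Big(\frac sNu^{p+1}-\frac12uu_t\Big).
\end{equation}
Using the symmetry of $A$ for each $\chi_\ell$, and integrating in $\ell$, we find
\begin{equation}\label{dE}
E'+\int Wu_t^2=\frac12\jb{u_t,[A,\chi]u}+\frac12\jb{u_t,\mc Cu}.
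\end{equation}

\subsection{Commutator estimates}
The first term on the right of \eqref{dE} is of lower order, because $s<1$.

\begin{lemma}\label{outer}
For every $\varsigma>0$ we have $|\jb{u_t,[A,\chi]u}|\le\varsigma(\mc D+\mc U)+C_\varsigma$.
\end{lemma}
\begin{proof}
Let $\Gamma_u=2uAu-A(u^2)=c\int|u(x)-u(y)|^2|x-y|^{-N-2s}dy$. Testing with a cut-off function and using the equation, we get $\int_{B_3}\Gamma_u\le C(\mc U+\mc D+1)$. In the formula
\[
[A,\chi]u=uA\chi+c\int\frac{(\chi(x)-\chi(y))(u(y)-u(x))}{|x-y|^{N+2s}}\,dy
\]
we split the integral at $|x-y|=r$. By \eqref{morrey}, $|[A,\chi]u|\le Cr^{1-s}\Gamma_u^{1/2}+C_r(u+1)$ in $B_3$, and $|[A,\chi]u|\le C|x|^{-N-2s}$ outside $B_3$. We take $r$ small and use Young's inequality.
\end{proof}

For the second term we need the kernel of $[A,\chi]G$, namely
\[
\mc T(x,z)=c\,\text{P.V.}\int\frac{\chi(x)-\chi(y)}{|x-y|^{N+2s}}|y-z|^{-2a}\,dy.
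\]
With $\beta=s/2$, it satisfies
\begin{equation}\label{T}
|\mc T(x,z)|\le C|x-z|^{\beta-N}\one_{B_4}(x)\one_{B_4}(z)+C\jb x^{-N-2s}\jb z^{-2a}.
\end{equation}
Indeed, let $|x|\le3$, $|z|\le4$ and $r=|x-z|$. By Taylor's formula and symmetry, the region $|x-y|<r/2$ contributes at most $Cr^{1-N}$. In its complement we use $|\chi(x)-\chi(y)|\le C|x-y|^\beta$ and obtain $Cr^{\beta-N}$. If $|x|\le3$ and $|z|\ge4$, splitting at $|x-y|=\frac12$ gives $C|z|^{-2a}$. If $|x|\ge3$, only $y\in B_2$ contributes.

\begin{lemma}\label{bilinear}
If $\psi$ is bounded and vanishes outside $B_8$, then
\begin{equation}\label{bil1}
|\jb{u_t,\mc CG\psi}|\le C\delta\,\mc D^{1/2}\Big(\int\Omega\psi^2\Big)^{1/2}.
\end{equation}
If $A\tilde u=0$ in $B_8$, then
\begin{equation}\label{bil2}
|\jb{u_t,\mc C\tilde u}|\le C\delta\,\mc D^{1/2}\int|\tilde u|\jb x^{-N-2s}.
\end{equation}
If $d(t,g)\le2\eta$, $\la\le1$ and $|\phi|\le U_g^p$, then
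\begin{equation}\label{bil3}
|\jb{u-U_g,\mc CG\phi}|\le o(1)\,\delta\,\omega(g).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mu_\ell=\min\{|x|/\ell,\ell/|x|\}^\e$ and $D_\ell=\int u_t^2\mu_\ell\jb{x/\ell}^{-N-2s}$. We claim that
\begin{equation}\label{onescale}
|\jb{u_t,[A,\chi_\ell]G\psi}|\le CD_\ell^{1/2}\Big(\int\mu_\ell\Omega_0\psi^2\Big)^{1/2}.
\end{equation}
We rescale to $\ell=1$. Since $\bar u$ satisfies \eqref{morrey}, the mean of $\Omega_0^{-a/\e}$ on $B_r$ is bounded for every $r$ up to the rescaled radius of $B_8$. By Young's inequality, the first term of \eqref{T} contributes at most $C\norm{u_t}_{L^{r_1}(B_4)}\norm\psi_{L^{r_1}(B_4)}$ for some $r_1=r_1(N,s)<2$. For small $\e$ the function $(\mu_1\Omega_0)^{-1/2}$ is bounded in $L^{2r_1/(2-r_1)}(B_4)$, so H\"older's inequality applies. For the second term we use the Cauchy--Schwarz inequality. Here the integral of $\jb z^{-4a}(\mu_1\Omega_0)^{-1}$ over the rescaled ball is bounded, provided that $\e<4a-N=N-4s$. This proves \eqref{onescale}. Since $\int_0^1\ell^{-\delta}\mu_\ell\frac{d\ell}\ell\le C|x|^{-\delta}$, we deduce \eqref{bil1}.

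Let $M$ be the integral in \eqref{bil2}. By \eqref{harm}, $|[A,\chi_\ell]\tilde u|\le CM\ell^{-2s}\jb{x/\ell}^{-N-2s}$. Its pairing with $u_t$ is at most $CM\ell^{N/2-2s}D_\ell^{1/2}$, which gives \eqref{bil2}.

For \eqref{bil3} we again rescale to $\ell=1$, and set $w=u-U_g$ and $e=\la/(1+|\xi|^2+\la^2)$. If $|\xi|+\la\le8$, the first term of \eqref{T} contributes at most
\[
C\int_{B_4}|w|\la^ar_g^{\beta-N}\le C\la^\beta\sum_{i\ge0}2^{i\beta}\min\{2^{2si}\eta,2^{-ai}\}=o(1)e^\beta,
\]
by \eqref{morrey} and $d\le2\eta$. If $|\xi|+\la>8$, then $U_g^p\le Ce^a$ in $B_4$. Moreover $\int\jb z^{-2a}U_g^p\le Ce^a$ and $U_g\ge ce^aU$. So all the other contributions are at most
\[
Ce^a\int|w|U^p\le Ce^a\min\{1,\eta e^{-ap}\}\le o(1)e^{a/2}\le o(1)e^\beta.
\]
In the original variables $e=\la\ell/(\ell^2+|\xi|^2+\la^2)$, and integration in $\ell$ gives \eqref{bil3}.
\end{proof}

\subsection{Endpoints of branches}
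Let $t_0<t_1$ be times in $J$ which are not endpoints of any branch; this excludes a countable set. We restrict all branches to $[t_0,t_1]$, and denote by $\mc B=\mc B(t_0,t_1)$ the sum of $\omega(g)$ over those endpoints of the restricted branches which have $|\xi|\le10$.

\begin{lemma}\label{ends}
We have $\displaystyle\mc B\le C\big(\mc U(t_0)+\mc U(t_1)\big)+\int_{t_0}^{t_1}\big(C\eta\mc H+C_\eta\mc D+C\big)\,dt$.
\end{lemma}
\begin{proof}
All sums are over $|\xi_j|\le20$. Since $\omega_j\le|x|^{-\delta}$ on the disjoint sets $S_j$, we have $\sum\omega_j\le C\mc U$ and $\sum\omega_j\la_j^N\le C$. This bounds the endpoints at $t_0$ and $t_1$.

Let $v_j=\int|u_t|U_j^p$. Along a branch consider $\varphi=\chi(\xi/10)\,\omega(g)\,(\tilde d-\eta)^+$. By \eqref{gdot}, $|\varphi'|\le C\omega_jv_j\one_{\{\tilde d\ge\eta\}}$. At the remaining endpoints counted in $\mc B$ we have $\varphi=\eta\,\omega(g)$. By Definition \ref{branch}, either $\varphi$ vanishes somewhere on the restricted branch, or the branch reaches $t_0$ or $t_1$. Since $v_j\one_{\{\tilde d\ge\eta\}}\le\eta^2\la_j^{-2s}\tilde d+\eta^{-3}\la_j^{2s}v_j^2$, we obtain
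\[
\mc B\le C\big(\mc U(t_0)+\mc U(t_1)\big)+C\int_{t_0}^{t_1}\Big(\eta(\mc H+1)+\eta^{-4}\sum\omega_j\la_j^{2s}v_j^2\Big)dt.
\]
Let $\mathsf M$ be the Hardy--Littlewood maximal function of $u_t\one_{B_{30}}$. Then $v_j\le C\la_j^a(\inf_{S_j}\mathsf M+\mc D^{1/2})$. As $2a+2s=N$, the last sum is at most $C\int|x|^{-\delta}\mathsf M^2+C\mc D$. This is bounded by $C\mc D$, because $|x|^{-\delta}$ is a Muckenhoupt $\mc A_2$ weight, uniformly in $\delta$.
\end{proof}

\subsection{The flux carried by the bubbles}
Let $\mc H_0$ be defined as $\mc H$, with the sum restricted to $|\xi_j|\le\frac14$.

\begin{proposition}\label{energy}
For every $\varsigma>0$,
\begin{multline*}
E(t_1)+\int_{t_0}^{t_1}\Big(\int Wu_t^2+c\delta\mc H_0\Big)dt\\
\le E(t_0)+C\delta\mc B+\int_{t_0}^{t_1}\Big(o(1)\delta\mc H+C_\eta\delta\mc D+\varsigma(\mc D+\mc U)+C_{\eta,\varsigma}\Big)dt.
\end{multline*}
\end{proposition}
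\begin{proof}
We cut each restricted branch into consecutive \emph{pieces} $I=[t_-,t_+]$. A piece ends when the distance from $g(t_-)$ reaches $\theta$, or when the branch ends. We write $\omega_I=\omega(g(t_-))$, and $[\cdot]_I$ for the increment over $I$. Every piece except the last one of its branch has $\int_I|\dot g|\ge\theta$. Hence
\begin{equation}\label{count}
\sum_{I:\,|\xi|\le10\text{ on }I}\omega_I\le C\int_{t_0}^{t_1}\mc H+C\mc B.
\end{equation}
A piece is \emph{selected} if $|\xi(t_-)|\le9$. We denote by $\sum'$ the sum over selected pieces, or over the bubbles which lie on them at a given time. Since the scales are $o(1)$, these bubbles include all those with $|\xi_j|\le8.5$, and they all have $|\xi_j|\le9.5$.

\emph{Step 1: removing the bubbles.} Let $f=u^p-\sum'U_j^p$, and write
\[
u=\textstyle\sum'U_j+G\big(\one_{B_8}(f-u_t)\big)+\tilde u.
\]
Then $A\tilde u=0$ in $B_8$. By Lemma \ref{ell} and $\sum'\la_j^a\le C\int_{B_{10}}u^p$, we have $\int|\tilde u|\jb x^{-N-2s}\le C(1+\mc D^{1/2})$. In $B_8$ the bubbles which are not selected satisfy $U_j\le1$, and
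\[
f^2\le C\Big(f_0^2+\mathfrak h+\sideset{}{'}\sum_{j\ne k}U_j^pU_k^p+1\Big).
\]
To see this, let $U_i$ be the largest selected bubble at the point, or $0$ if there is none. Then $(\sum'_{j\ne i}U_j^p)^2\le\sum'_{j\ne k}U_j^pU_k^p$. If $u>2U_*$, then $|u^p-U_i^p|\le f_0$. If $u\le2U_i$, then $|u^p-U_i^p|^2\le CU_i^{2p-1}|u-U_i|\le C\mathfrak h$. In the remaining case $2U_i<u\le2$.

By \eqref{bil1}, \eqref{bil2}, \eqref{sum1} and Proposition \ref{away}, it follows that
\begin{equation}\label{rest}
\big|\jb{u_t,\mc C(u-\textstyle\sum'U_j)}\big|\le C\delta\mc D^{1/2}(\mc D+\mc Q+\mc H+1)^{1/2}\le\eta\delta\mc H+C_\eta\delta(\mc D+1).
\end{equation}

\emph{Step 2: the flux of one bubble.} Let $\Psi(g)=\frac sN\int W_0U_g^{p+1}$. From $AU_g=U_g^p$ we get
\[
\frac12\jb{\partial_tU_g,\mc CU_g}=\frac{p-1}2\int W_0U_g^p\partial_tU_g=\frac d{dt}\Psi(g).
\]
Hence
\begin{equation}\label{one}
\frac12\jb{u_t,\mc CU_g}=\frac d{dt}\Big(\Psi(g)+\frac12\jb{u-U_g,\mc CU_g}\Big)-\frac12\jb{u-U_g,\mc C\partial_tU_g}.
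\end{equation}
Since $\partial_tU_g=G(\partial_tU_g^p)$, by \eqref{bil3} the last term is at most $o(1)\delta\omega|\dot g|$.

We compare $\Psi$ with a function adapted to Proposition \ref{expand}. Let
\[
\bar R=|\xi|+2C_1\la,\qquad\varrho=\bar R+\bar R^{1-\e}\la^\e,\qquad\bar\Psi(g)=W_0(\varrho)\,\frac sN\int U^{p+1}.
\]
By \eqref{W}, $|W_0(r)-W_0(\varrho)|\le2\delta\min\{r,\varrho\}^{-\delta}|\log(r/\varrho)|$. We take $r=|\xi+\la y|$ and $y_0=-\xi/\la$. If $\la\jb y\le|\xi|/2$, then $|\log(r/\varrho)|\le C(\la\jb y/\bar R)^\e$. Otherwise $\bar R\le C\la\jb y$ and $c|y-y_0|/\jb y\le r/\varrho\le C\jb y$. In both cases
\[
|W_0(r)-W_0(\varrho)|\le C\delta\,\omega(g)\jb y^{2\e}(1+|y-y_0|^{-\e}).
\]
Integrating against $U^{p+1}$ and using \eqref{bil3}, we see that
\[
\Theta:=\Psi-\bar\Psi+\tfrac12\jb{u-U_g,\mc CU_g}\quad\text{satisfies}\quad|\Theta|\le C\delta\omega(g).
\]
If $8\le|\xi|\le10$, then $\bar\Psi=0$ and $\Psi\le C\delta\la^N$, so that $|\Theta|\le o(1)\delta\omega(g)$. The sum $\sum'[\Theta]_I$ telescopes. It leaves only endpoints of restricted branches and transitions between selected and unselected pieces, and at the latter $8\le|\xi|\le10$. By \eqref{one} and \eqref{count},
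\begin{equation}\label{tele}
\frac12\int_{t_0}^{t_1}\sideset{}{'}\sum\jb{u_t,\mc CU_j}\,dt\le\sideset{}{'}\sum[\bar\Psi]_I+C\delta\mc B+o(1)\delta\int_{t_0}^{t_1}\mc H.
\end{equation}

\emph{Step 3: the sign.} Let $\mc X_I$ be the left hand side in Proposition \ref{expand}, and let $m_I=\int_I\la^{-2s}m\,dt+o(1)$. Since $|[\xi]_I|\le2\la(t_-)\mc X_I$, that proposition gives
\[
C_1[\la]_I\ge\la(t_-)(\mc X_I-Cm_I),\qquad[\bar R]_I\ge-C\la(t_-)m_I.
\]
We regard $\bar\Psi$ as a function of $(\bar R,\la)$. By \eqref{W},
\[
0\le-\la\,\partial_{\bar R}\bar\Psi\le C\delta\omega,\qquad c\delta\omega\one_{\{\varrho\le1\}}\le-\la\,\partial_\la\bar\Psi\le C\delta\omega.
\]
Therefore
\[
[\bar\Psi]_I\le-c\delta\omega_I\mc X_I\one_{\{|\xi(t_-)|\le1/3\}}+C\delta\omega_Im_I.
\]
This holds also when $[\la]_I<0$, since in that case $\mc X_I+|[\la]_I|/\la(t_-)\le Cm_I$. Summing and using \eqref{count}, we get
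\[
\sideset{}{'}\sum[\bar\Psi]_I\le\delta\int_{t_0}^{t_1}\big(-c\mc H_0+C\mc M+o(1)\mc H\big)\,dt+C\delta\mc B.
\]
We bound $\mc M$ by Proposition \ref{away}. The claim follows from \eqref{dE}, \eqref{rest}, \eqref{tele} and Lemma \ref{outer}.
\end{proof}

\section{The blow-up rate}\label{sec_proof}

For a solution on $(0,T)$ and $0<\tau<T/2$, we define the scale invariant quantity
\[
\mc E(\tau)=\sup_{x_0\in\R^N}\int_{T-2\tau}^{T-\tau}\int_{|x-x_0|<\tau^{1/2s}}\Big(\frac{\tau^{1/2s}}{|x-x_0|}\Big)^\delta\Big(\frac{u^{p+1}}\tau+u_t^2\Big)\,dx\,dt.
\]

\subsection{A decay estimate}
\begin{proposition}\label{decay}
The parameters $\eta$ and $\delta$ can be fixed, depending only on $N$ and $s$, so that the following holds. In the setting of Section \ref{sec_bub}, with $T=0$, for every $\Lambda\ge4$ we have
\[
\mc E(1)\le C\Lambda^{-\delta/2s}\mc E(\Lambda)+C_\Lambda.
\]
The same bound holds for $\la_j^{-\delta}$, for every bubble at any time $t\in[-2,-1]$.
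\end{proposition}
\begin{proof}
Let $\mc D_0=\int_{B_1}|x|^{-\delta}u_t^2$ and $\mc U_0=\int_{B_1}|x|^{-\delta}u^{p+1}$. All our quantities can be centred at any point $x_0$, which we show as a superscript. The branches do not depend on $x_0$. If $\mc Y$ is one of $\mc D,\mc U,\mc H$, then, summing over a fine lattice,
\begin{equation}\label{cover}
\mc Y^{x_0}\le C\sum_z\jb z^{-N-s}\mc Y_0^{x_0+z}.
\end{equation}

Let $\zeta$ be the function on $J$ which grows linearly from $0$ to $1$ on $[-2\Lambda,-\Lambda]$, decreases linearly to $\frac12$ on $[-\Lambda,-2]$, and equals $\frac12\big(\frac23|t+\frac12|\big)^{1+N/2s}$ on $[-2,-\frac12]$. Let $\varpi=-\zeta'\one_{\{t>-\Lambda\}}$, and set
\[
\mathbf D=\sup_{x_0}\int\zeta\mc D_0^{x_0},\quad\mathbf H=\sup_{x_0}\int\zeta\mc H_0^{x_0},\quad\mathbf U=\sup_{x_0}\int\varpi\,\mc U_0^{x_0},\quad\mathbf I=\Lambda^{-\delta/2s}\mc E(\Lambda).
\]
These numbers are finite, since $u$ and $u_t$ are bounded on $\R^N\times J$.

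We average Proposition \ref{energy} and Lemma \ref{ends}, uniformly in $t_0\in(-2\Lambda,-\Lambda)$ and with density $\varpi$ in $t_1$. This turns $\int_{t_0}^{t_1}dt$ into $\int\zeta\,dt$. The averages of $E(t_0)$ and $\mc U(t_0)$ are at most $C(\mathbf I+1)$. Since $\zeta\le C\Lambda\varpi$ for $t>-\Lambda$, we have $\int\zeta\mc U\le C\Lambda(\mathbf I+\mathbf U)$. To bound the average of $E(t_1)$ from below, we use \eqref{E} and
\[
\frac12\varpi|uu_t|\le\frac12\zeta u_t^2+\frac s{2N}\varpi u^{p+1}+C\varpi(\varpi/\zeta)^{N/2s},
\]
where the last term is bounded. Using \eqref{cover} and taking the supremum over $x_0$, we arrive at
\[
\mathbf U+\mathbf D+\delta\mathbf H\le C\mathbf I+o(1)\delta\mathbf H+(C_\eta\delta+C\varsigma)\mathbf D+C\delta\mathbf U+C\varsigma\Lambda(\mathbf I+\mathbf U)+C_{\eta,\varsigma}\Lambda.
\]
We fix $\eta$ so that $o(1)\le\frac12$, then $\delta$ so that $(C+C_\eta)\delta\le\frac14$, and finally we take $\varsigma=c/\Lambda$. Thus
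\[
\mathbf U+\mathbf D+\mathbf H\le C\mathbf I+C_\Lambda.
\]
Since $\zeta,\varpi\ge c$ on $[-2,-1]$, this bounds $\mc E(1)$.

Let now $g_j$ be a bubble at a time $t\in[-2,-1]$, and put the origin at $\xi_j$, so that $\omega(g_j)=\la_j^{-\delta}$. We follow $\chi(\xi/5)\omega(g)$ backwards along the branch. Its derivative is at most $C\omega|\dot g|$ in absolute value. Hence $\la_j^{-\delta}\le\mc B(t_0,t_1)+C\int_{t_0}^{t_1}\mc H$ whenever $t_0<-\Lambda$ and $t_1>-1$. The same average and Lemma \ref{ends} give the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We fix $\Lambda$ so that $C\Lambda^{-\delta/2s}\le\frac12$ in Proposition \ref{decay}. By scaling,
\[
\mc E(\tau)\le\tfrac12\mc E(\Lambda\tau)+C\quad\text{whenever }\Lambda\tau<T/2.
\]
Since $\mc E$ is locally bounded in $(0,T/2)$, iteration gives $\limsup_{\tau\to0}\mc E(\tau)\le C$. Hence there is $C_*=C_*(N,s)$ such that, for all small $\tau$, the rescaled solution $\tau^{a/2s}u(\tau^{1/2s}x,T+\tau t)$ satisfies
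\begin{equation}\label{final}
\mc E(1)\le C_*,\qquad\la_j\ge1/C_*\ \text{ for all bubbles at times }t\in[-2,-1].
\end{equation}
Since $a/2s=1/(p-1)$, it remains to show that \eqref{final} implies $\norm{u(-1)}_\infty\le C$.

Suppose that $u_i$ satisfy \eqref{final} and $\norm{u_i(-1)}_\infty\to\infty$. Let $t_i$ maximize $(t+2)^{a/2s}\norm{u_i(t)}_\infty$ on $[-2,-1]$. Let $\ell_i=\norm{u_i(t_i)}_\infty^{-1/a}$, and choose $x_i$ with $u_i(x_i,t_i)\ge\frac12\ell_i^{-a}$. Then $\ell_i\to0$ and $\tau_i=(t_i+2)\ell_i^{-2s}\to\infty$. The solutions
\[
v_i(y,t)=\ell_i^au_i(x_i+\ell_iy,t_i+\ell_i^{2s}t)
\]
are uniformly bounded for $-\tau_i/2\le t\le0$. A subsequence converges locally uniformly to a bounded ancient solution $v$ with $v(0,0)\ge\frac12$. By \eqref{final}, for every $R>0$,
\[
\int_{-\tau_i/2}^0\int_{B_R}|\partial_tv_i|^2\le C_*(R\ell_i)^\delta\to0.
\]
So $v$ is stationary. By \eqref{morrey}, $\fint_{B_R}v\le CR^{-a}$ for all $R$. Lemma \ref{ell} then gives $v=G(v^p)$, and $v=U_g$ by (F1). By dominated convergence and Lemma \ref{modul}, $u_i$ has a balanced pair at time $t_i$ with $d\to0$ and $\la=O(\ell_i)$. For large $i$ it is a bubble, which contradicts \eqref{final}. \qed

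\section{Open problems}\label{sec_open}

We close with some questions which our method leaves unanswered.

The assumption $N>4s$ is used throughout, starting with the square integrability of $Z_0$ in Proposition \ref{linear}. For $2s<N\le4s$ the motion of a bubble is governed by its tail, and Proposition \ref{expand} would have to be replaced by a different argument.

Positivity is needed in Lemma \ref{kaplan}, in (F1) and in the sign of $\mc N$. In view of \cite{MTZ}, it is natural to ask whether sign-changing blow-up is also of type I when $N>6s$.

Finally, Theorem \ref{main} makes the self-similar rescalings of $u$ precompact, but we have not identified their limits. We expect that the limit superior in Theorem \ref{main} is a limit, equal to $(p-1)^{-1/(p-1)}$.

\end{document}
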